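\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{intromain}{Theorem \ref{thm:main}}
\newtheorem*{introcor}{Corollary \ref{cor:fields}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\Roman*)}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
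\newcommand{\fc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}

\title[Polynomial recurrence along IP sets in the rationals]{On polynomial multiple recurrence along IP sets in the rationals and in number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Bergelson and McCutcheon, the parameter in the polynomial Szemer\'edi theorem can be taken from any prescribed IP set of integers. The published proofs rely on finite generation and do not apply over $\Q$. We prove the IP polynomial Szemer\'edi theorem over $\Q$, over every number field and, more generally, for polynomial maps on any abelian group of finite rank. For example, every subset of $\Q$ of positive upper Banach density contains arbitrarily long arithmetic progressions whose step is the square of a sum of reciprocals of distinct primes. The proof replaces primitive extensions by towers of compact extensions described by cubic measures. Its main step is a procedure that makes the parameters of the different levels of such a tower independent of one another.
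\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Szemer\'edi's theorem \cite{Sz} finds arithmetic progressions of every length in every dense set of integers. Much more is now known about the steps of these progressions. Bergelson and Leibman \cite{BL96} showed that they may be taken to be values of a polynomial, and Furstenberg and Katznelson \cite{FK} showed that they may be taken from a set of finite sums. This paper is about imposing both restrictions at once. Let $S$ and $G$ be abelian groups.
\begin{itemize}
\item A subset of $S$ is an \emph{IP set} if, for some sequence $(s_i)_{i\in\N}$, it contains $\sum_{i\in\alpha}s_i$ for every finite non-empty $\alpha\subseteq\N$. It is \emph{IP$^*$} if it meets every IP set or, equivalently, if it belongs to every idempotent ultrafilter on $S$; see \cite{HS}.
\item A map $v\colon S\to G$ is \emph{polynomial of degree at most $d$} if it is annihilated by any $d+1$ of the operators $\partial_hv(s)=v(s+h)-v(s)$.
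\item The \emph{upper Banach density} $d^*(E)$ of $E\subseteq G$ is the supremum of the values given to $1_E$ by translation invariant means on $G$.
\end{itemize}
Let $v_1,\dots,v_k\colon S\to G$ be polynomial maps vanishing at $0$, let $(T_g)_{g\in G}$ be a measure preserving action on a probability space $(X,\mu)$, and suppose $\mu(A)>0$. We are interested in the size of the set of return times
\begin{equation}\label{eq:returns}
R=\big\{s\in S \ \big|\ \mu\big(A\cap T_{v_1(s)}^{-1}A\cap\dots\cap T_{v_k(s)}^{-1}A\big)>0\big\}.
\end{equation}
The following three results are the closest to ours. In each, the $v_i$ are ordinary polynomials over the ring in question.

\medskip
\noindent\textbf{Theorem A} (Bergelson--McCutcheon \cite{BM}). \emph{If $S=\Z^a$ and $G=\Z^b$, then $R$ is IP$^*$.}

\smallskip
\noindent\textbf{Theorem B} (Bergelson--Robertson \cite{BR1}). \emph{If $S$ and $G$ are finite dimensional vector spaces over a countable field and $k=1$, then $R$ contains a set obtained from an IP$^*$ set by deleting a set of zero upper Banach density.}

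\smallskip
\noindent\textbf{Theorem C} (De--Saikh \cite{DS}). \emph{If $S=G$ is a commutative ring whose additive group is minimax, such as $\Z[1/m]$, and $k=1$, then $R$ is IP$^*$.}
\medskip

The case $k=1$ of Theorem A is due to Bergelson, Furstenberg and McCutcheon \cite{BFM}. Theorem A was generalized by McCutcheon \cite{McC} and Zorin-Kranich \cite{ZK}, in both cases under the hypothesis that a certain group of derivatives is finitely generated. Over countable fields, polynomial multiple recurrence was established by Bergelson, Leibman and McCutcheon \cite{BLM}. Neither their theorem nor Theorem B produces a return time in a prescribed IP set, which will typically have density zero.

This leaves the question of whether Theorem A is true over $\Q$. The difficulty caused by the lack of finite generation was pointed out in \cite{BR2}, and the case of $\Q$, which is not minimax, is left open in \cite{DS} even for $k=1$. The difficulty is visible already for $v(s)=s^2$ and the IP set generated by the reciprocals of the primes. The derivatives $t\mapsto 2st$ bring in new primes for ever, so the group they generate satisfies neither the ascending nor, modulo any finitely generated subgroup, the descending chain condition.

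\subsection{Results}

An abelian group has \emph{rank at most $\rho$} if each of its finitely generated subgroups is generated by $\rho$ elements. The groups $\Q^a$, their subgroups and their quotients have finite rank.

\begin{intromain}
If $S$ has finite rank, then for every idempotent ultrafilter $p$ on $S$,
\[\lim_{s\to p}\ \mu\big(A\cap T_{v_1(s)}^{-1}A\cap\dots\cap T_{v_k(s)}^{-1}A\big)>0.\]
In particular, the set $R$ in \eqref{eq:returns} is IP$^*$.
\end{intromain}

Thus Theorem A holds over $\Q$ and over every number field. The combinatorial form of this statement is as follows.

\begin{introcor}
Let $\KK$ be a number field, let $v_1,\dots,v_k\colon\KK^a\to\KK^b$ be polynomials vanishing at $0$, and let $E\subseteq\KK^b$ satisfy $d^*(E)>0$. Every IP set in $\KK^a$ contains an element $s$ for which
\[d^*\big(\{x \mid x,\,x+v_1(s),\dots,x+v_k(s)\in E\}\big)>0.\]
\end{introcor}

The example in the abstract is the case $\KK=\Q$, $v_j(s)=js^2$. Since minimax groups have finite rank, the theorem also covers the rings in \cite[Question 7.2]{DS}. It says nothing about fields of infinite degree over their prime field, nor about finite IP sets. Those problems are tied to the density polynomial Hales--Jewett conjecture; see \cite{Z}.

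The proofs in \cite{FK,BM} use the ascending chain condition to find an extension that is compact in some directions and mixing in all others. We do not look for such an extension inside $X$. We work in a larger space, whose functions depend on generic elements of $S$, and there we build towers of compact extensions (Section \ref{sec:towers}). When each level of a tower has its own parameters, placed after those of the levels below, the tower cuts out a factor of $X$ (Section \ref{sec:basic}). Bergelson's PET induction \cite{B} controls a multiple correlation by a tower all of whose levels share one parameter. The heart of the proof is to separate these parameters (Lemmas \ref{lem:generation} and \ref{lem:separation}), and this is where the infinitely many primes must be dealt with.

Several ideas are borrowed. The cubic measures are IP analogues of those of Host and Kra \cite{HK,H}. Their relation to almost periodic functions follows Tao \cite{T}, and Lemma \ref{lem:concat} is in the spirit of the concatenation theorems of Tao and Ziegler \cite{TZ}. The proof of Theorem \ref{thm:projection} follows the scheme of \cite{BFM} and uses a spectral measure on the space of subgroups, as in \cite{DS}. The final coloring argument is adapted from \cite{FK,BM}.

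Sections \ref{sec:generic} and \ref{sec:rank} contain the algebraic and Hilbert space preliminaries, and Sections \ref{sec:towers} and \ref{sec:basic} develop the towers. We prove multiple mixing in Section \ref{sec:mixing} and multiple recurrence in Section \ref{sec:recurrence}.

\section{Polynomial maps and generic variables}\label{sec:generic}

Throughout, $S$ has rank at most $\rho_0$, and so is countable. All polynomial maps have degree at most $d$, and $[n]=\{1,\dots,n\}$. We fix an idempotent ultrafilter $p$ on $S$, so that $\lim_{s\to p}\lim_{t\to p}a(s+t)=\lim_{s\to p}a(s)$ for bounded $a$. We may assume that $p$ is not principal, since otherwise it is concentrated at $0$. Replacing $S$ by a subgroup that belongs to $p$ and has least possible torsion-free rank, we may also assume that
\begin{equation}\label{eq:full}
S/\langle E\rangle \text{ is a torsion group for every } E\in p.
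\end{equation}

\begin{definition}
Our variables range over $S$ and are linearly ordered by a relation $\ll$. For a finite set $\beta$ of variables, $x_\beta$ denotes their sum.
\begin{enumerate}
\item A statement about $x_1\ll\dots\ll x_n$ holds \emph{generically} if it holds for $p$-most $x_1$, for $p$-most $x_2$, \dots, for $p$-most $x_n$. An unadorned $\lim$ is the corresponding iterated limit over all variables present.
\item An \emph{expansion} of an expression in $x_1\ll\dots\ll x_n$ is obtained by substituting $x_{\beta_i}$ for $x_i$, where $\beta_1\ll\dots\ll\beta_n$ are non-empty finite sets of variables. By idempotence, expansions preserve limits and generic truth.
\item A \emph{round} in $S^n$ is an increasing $n$-tuple of variables. A \emph{$K$-round variable} is a sum $y_1+\dots+y_K$ of rounds $y_1\ll\dots\ll y_K$.
\end{enumerate}
\end{definition}

Every polynomial map $\varphi$ satisfies
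\begin{equation}\label{eq:cube}
\varphi(c)=-\sum_{\emptyset\ne\beta\subseteq[d+1]}(-1)^{|\beta|}\,\varphi\Big(c+\sum_{i\in\beta}z_i\Big).
\end{equation}

\begin{lemma}\label{lem:poly}
Let $\varphi\colon S^n\to\Gamma$ be a polynomial map into an abelian group, and put $\rho=\binom{n\rho_0+d}{d}$.
\begin{enumerate}
\item The values of $\varphi$ generate a group of rank at most $\rho$, and so do the translates $\varphi(c+\cdot)$, $c\in S^n$.
\item If $\varphi$ generically takes values in a finite set, then $\varphi=\varphi(0)$ generically.
\item If $L\le\Gamma$ and $\varphi$ is generically torsion modulo $L$, then all its values are. Consequently, for generic $K$-round variables $s_1\ll\dots\ll s_\rho$, all values of $\varphi$ are torsion modulo $\langle\varphi(s_1),\dots,\varphi(s_\rho)\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
(I) Finitely many elements of $S^n$ lie in a subgroup with $n\rho_0$ generators. By Newton's interpolation formula, the values of $\varphi$ there lie in a group with $\rho$ generators. The map $c\mapsto\varphi(c+\cdot)$ is polynomial as well.

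(II) The map $\varphi$ is generically equal to a constant. By \eqref{eq:cube}, the result of setting one variable equal to $0$ is an integer combination of expansions of $\varphi$, with coefficients summing to $1$. It is therefore generically equal to the same constant. Do this for each variable in turn.

(III) Passing to a quotient, we must show that if $\Gamma$ is torsion-free and $\varphi$ vanishes generically, then $\varphi=0$. Treating one variable at a time, starting with the last, we may take $n=1$. For $p$-most $h$ the map $\partial_h\varphi$ vanishes generically, hence identically, by induction on the degree. By \eqref{eq:full}, each polynomial $m\mapsto\varphi(ms)$ on $\Z$ is then periodic, hence constant. So $\varphi$ is constant, and $\varphi=0$.

For the last assertion, apply this to $\varphi(y_1+\dots+y_K)$. Until all values are torsion modulo the group generated so far, each new generic value raises its torsion-free rank.
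\end{proof}

\section{Consequences of finite rank}\label{sec:rank}

\subsection{Generic values generate}

In this subsection, $\varphi\colon S^n\to\Gamma$ is polynomial, $\Gamma$ is a \emph{torsion} group generated by the values of $\varphi$, and $\rho$ is as in Lemma \ref{lem:poly}. For a prime $\ell$, let $b_\ell$ be the component of $b\in\Gamma$ in the $\ell$-primary part $\Gamma_\ell$. It is a multiple of $b$, and it vanishes for all but finitely many $\ell$.

The group $\Gamma_\ell$ is a direct sum of at most $\rho$ cyclic or quasicyclic groups; see \cite{F}. Hence it satisfies the descending chain condition, a chain of its subgroups has at most $\rho$ infinite factors, and each of its quotients has only finitely many elements of each order. By the descending chain condition there is a smallest subgroup $\Delta_\ell\le\Gamma_\ell$ such that
\begin{equation}\label{eq:tail}
\text{for every } c\in S^n,\qquad \varphi(c+y)_\ell-\varphi(c)_\ell\in\Delta_\ell\quad\text{for generic rounds } y.
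\end{equation}
By iteration, \eqref{eq:tail} also holds when $y$ has several rounds. Put $\Delta=\bigoplus_\ell\Delta_\ell$. The generic set in \eqref{eq:tail} depends on $\ell$, so $\varphi(c+y)-\varphi(c)$ need not lie in $\Delta$.

Call a list $c_1,\dots,c_\rho\in S^n$ \emph{spanning} if every translate of $\varphi$ has a positive multiple in the group generated by the maps $\varphi(c_i+\cdot)$. Generic lists are spanning, by Lemma \ref{lem:poly}. A spanning list remains so when the same element is added to each of its terms.

\begin{lemma}\label{lem:tail}
Let $M=\rho(\rho+1)$, let $c_1,\dots,c_M$ be a concatenation of $\rho+1$ spanning lists, and let $b\in\Delta$. For generic rounds $y_1\ll\dots\ll y_M$, we have $b\in\langle\varphi(c_j+y_j)\mid j\le M\rangle$.
\end{lemma}

\begin{proof}
Fix $\ell$. For $0\le k\le M$, let $C_k$ be the subgroup of those elements of $\Gamma_\ell$ that generically lie in $\langle\varphi(c_j+y_j)_\ell\mid j>k\rangle$. Then $C_M\le\dots\le C_0$, and we must show that $\Delta_\ell\le C_0$.

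Suppose that the order of $\varphi(c_k+y)_\ell$ modulo $C_k$ is not generically bounded. For each $e$, the cyclic group that it generates in $\Gamma_\ell/C_k$ generically has a subgroup of order $\ell^e$. There are finitely many candidates for this subgroup, so it is generically independent of $y$, and it therefore lies in $C_{k-1}/C_k$. Thus $C_{k-1}/C_k$ is infinite. This can happen for at most $\rho$ indices $k$.

So for all $c_k$ in one of the spanning lists, $\varphi(c_k+y)_\ell$ has generically bounded order modulo $C_0$. The same then holds for $\varphi(c+y)_\ell$, for every $c$. By Lemma \ref{lem:poly} (II), $C_0$ satisfies \eqref{eq:tail}.
\end{proof}

The next lemma recovers $\varphi(y)$ from boundedly many values of $\varphi$, each of which involves two variables of its own.

\begin{lemma}\label{lem:generation}
Let $M=\rho(\rho+2)$. For generic
\[z_1\ll\dots\ll z_M\ll y\ll w\ll y_1\ll\dots\ll y_M\]
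we have $\varphi(y)\in\langle\varphi(z_i+y+w+y_i)\mid i\le M\rangle$. Here $y$ and the $y_i$ are rounds, the $z_i$ have any positive number of rounds, and $w$ is $0$ or has any number of rounds.
\end{lemma}

\begin{proof}
Fix generic $z_1,\dots,z_M$. They form $\rho+2$ spanning lists, so there are integers $m\ge1$ and $m_i$ with $m\varphi=\sum_{i\le\rho}m_i\varphi(z_i+\cdot)$. We claim that for generic $y$ and \emph{all} primes $\ell$,
\[\varphi(y)_\ell\in\langle\varphi(z_i+y)_\ell\mid i\le\rho\rangle+\Delta_\ell .\]
This is clear if $\ell\nmid m$. For the finitely many $\ell\mid m$, we have $\varphi(y)_\ell\equiv\varphi(0)_\ell$ modulo $\Delta_\ell$ by \eqref{eq:tail}. For the finitely many $\ell$ with $\varphi(0)_\ell\ne0$, we also have $\varphi(z_1+y)_\ell\equiv\varphi(0)_\ell$, because $z_1$ is generic. The claim follows.

Fix such a $y$, and then fix generic $w,y_1,\dots,y_\rho$. For the finitely many $\ell$ with $\varphi(y)_\ell\ne0$, \eqref{eq:tail} gives $\varphi(z_i+y)_\ell\equiv\varphi(z_i+y+w+y_i)_\ell$ modulo $\Delta_\ell$ for $i\le\rho$. Summing over these $\ell$, we find $b\in\Delta$ with
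\[\varphi(y)-b\in\langle\varphi(z_i+y+w+y_i)\mid i\le\rho\rangle.\]
Now apply Lemma \ref{lem:tail} to $b$ and the elements $z_j+y+w$, $j>\rho$.
\end{proof}

\subsection{Limits of projections}

Call a family $(\Pi_\lambda)$ of commuting orthogonal projections, indexed by an abelian group, \emph{coherent} if $\Pi_0=I$ and $\Pi_\lambda\Pi_{\lambda'}\le\Pi_{\lambda-\lambda'}$.

\begin{lemma}\label{lem:strong}
If $(\Pi_\lambda)_{\lambda\in\Gamma}$ is coherent and $\varphi\colon S^n\to\Gamma$ is polynomial, then $\lim\Pi_{\varphi(y)}$ exists in the strong operator topology.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is countable. Suppose first that $n=1$, and fix a vector $\xi$. The joint spectral measure $m$ of the projections with respect to $\xi$ lives on $\{0,1\}^\Gamma$, and by coherence it is concentrated on subgroups $H\le\Gamma$. Put $A(s)=\{H\mid\varphi(s)\in H\}$, so that
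\[\|(\Pi_{\varphi(s)}-\Pi_{\varphi(s')})\xi\|^2=m\big(A(s)\triangle A(s')\big).\]
Let $g$ be the weak limit of $1_{A(s)}$ in $L^2(m)$. It suffices to show that $g$ is an indicator function, for then the convergence is strong.

For finitely generated $L\le\Gamma$, let $\Sigma_L$ be the set of $H\ge L$ with $H/L$ torsion. These countably many sets cover all subgroups, so we may work on one of them. If some value of $\varphi$ is not torsion modulo $L$, then $g=0$ on $\Sigma_L$ by Lemma \ref{lem:poly} (III). Otherwise, let $\Delta$ be the group attached above to $\varphi$ modulo $L$. For $b\in\Delta$ and generic $c_1\ll\dots\ll c_M\ll y_1\ll\dots\ll y_M$, Lemma \ref{lem:tail} shows that $b\in H/L$ for all $H\in\Sigma_L\cap\bigcap_jA(c_j+y_j)$. Taking weak limits, one variable at a time, gives $g^M=0$ where $b\notin H/L$. Thus $\Delta\le H/L$ almost everywhere on $\Sigma'=\Sigma_L\cap\{g>0\}$.

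For fixed $s$ and generic $y$, we have $\varphi(s)\in\Z\varphi(s+y)+\Delta$ modulo $L$, by \eqref{eq:tail} at the finitely many primes where $\varphi(s)$ is non-zero. Hence $A(s+y)\subseteq A(s)$ on $\Sigma'$. The two sets have the same limiting measure there, so their difference has limiting measure zero.

Now let $s_1\ll\dots\ll s_{d+1}\ll y$. On $\Sigma'$, and up to sets of limiting measure zero, $A(s_\beta+y)=A(s_{\min\beta})$ for each non-empty $\beta$. By \eqref{eq:cube}, it follows that $\bigcap_jA(s_j)\subseteq A(y)$ in the same sense. Therefore $\int_{\Sigma'}g^{d+1}(1-g)\,dm=0$, as required.

For $n>1$, the strong limits $\lim_x\Pi_{\chi(x)}$, indexed by the polynomial maps $\chi\colon S\to\Gamma$, form a coherent family. Apply induction to the polynomial map $y'\mapsto\varphi(y',\cdot)$ on $S^{n-1}$.
\end{proof}

\begin{theorem}\label{thm:projection}
Let $(U_g)_{g\in G}$ be an orthogonal or unitary representation. For each polynomial $\psi\colon S\to G$ with $\psi(0)=0$, the weak limit $\Pi_\psi=\lim U_{\psi(t)}$ is the orthogonal projection onto $\{\xi\mid\lim\|U_{\psi(t)}\xi-\xi\|=0\}$. These projections form a coherent family.
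\end{theorem}

\begin{proof}
An idempotent contraction is an orthogonal projection, and $\Pi_\psi\xi=\xi$ if and only if $U_{\psi(t)}\xi\to\xi$ in norm. So everything follows once we know that $\Pi_\psi^2=\Pi_\psi$. We use induction on the degree, the case $\psi=0$ being trivial.

The maps $\psi_s(t)=\psi(s+t)-\psi(s)-\psi(t)$ have lower degree and depend polynomially on $s$. By Lemma \ref{lem:strong}, $\Pi_{\psi_s}$ converges strongly to a projection $\Pi$. If $\Pi\xi=\xi$, then
\[\Pi_\psi\xi=\lim_s\lim_tU_{\psi(s)}U_{\psi(t)}U_{\psi_s(t)}\xi=\Pi_\psi^2\xi .\]
If $\Pi\xi=0$, then $\lim_s\lim_t\langle U_{\psi(s+t)}\xi,U_{\psi(t)}\xi\rangle=\lim_s\langle U_{\psi(s)}\Pi_{\psi_s}\xi,\xi\rangle=0$. The average of the $L$ vectors $U_{\psi(t_l+\dots+t_L)}\xi$, $l\le L$, therefore has limiting norm $\|\xi\|/\sqrt L$. Its weak limit is $\Pi_\psi\xi$, so $\Pi_\psi\xi=0$.
\end{proof}

\section{Towers of compact extensions and their cubic measures}\label{sec:towers}

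We may assume that $G$ is countable and, coding points by their visits to $A$, that it acts by homeomorphisms of a compact metric space $X$. Functions are real valued, and $T_gf=f\circ T_g$.

From now on the variables are indexed by $\Q$, so that there is always room to insert new ones. An object is \emph{finitary} if it is a function of finitely many variables. Variables are \emph{fresh} if they follow all others under discussion.

The bounded finitary functions with values in $L^\infty(X)$ form an algebra with a positive functional $\tau(F)=\lim\int F\,d\mu$. By the Gelfand representation, we regard them as an $L^2$-dense subalgebra of $L^\infty(\Omega)$ for a probability space $(\Omega,\tau)$. This algebra contains $L^\infty(X)$. Every finitary $G$-valued function $\gamma$ defines an automorphism $T_\gamma$ of $L^\infty(\Omega)$, and so does every order automorphism of $\Q$.

A \emph{factor of $\Omega$} is the algebra of bounded functions measurable for some sub-$\sigma$-algebra, provided that it is invariant under all $T_\gamma$. A \emph{factor of $X$} is defined in the same way using the $T_g$.

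\begin{definition}\label{def:tower}
A \emph{direction} is a finitary function whose values are polynomial maps $S\to G$ vanishing at $0$. A \emph{level} is a finite tuple $\Psi=(\psi_1,\dots,\psi_k)$ of directions; we write $\Psi(t)=\psi_1(t_1)+\dots+\psi_k(t_k)$ for $t_1\ll\dots\ll t_k$, and $\Pi_\Psi=\Pi_{\psi_1}\cdots\Pi_{\psi_k}$. A \emph{tower} is a finite sequence of levels, written from the top down. To a tower $\fa$ we attach the following objects.
\begin{enumerate}
\item A factor $\cK_\fa$ of $\Omega$. If $\fa$ is empty, it consists of the constants. If $\fa=(\Psi,\fb)$, it consists of the bounded $F$ with this property: for each $\eps>0$ there are bounded finitary $g_1,\dots,g_M$ such that, for all sufficiently late $t$,
\[\Big\|T_{\Psi(t)}F-\sum_lc_lg_l\Big\|_2<\eps\quad\text{for some } c_l\in\cK_\fb \text{ with } |c_l|\le1.\]
\item A finitary measure $\nu_\fa$ on $X^q$, where $q=2^r$ and $r$ is the number of levels. It is $G$-invariant and has marginals $\mu$. We put $\nu_\emptyset=\mu$, and let $\nu_{(\Psi,\fb)}$ be the weak$^*$ limit of $(\mathrm{id}\times T_{\Psi(t)})_*\nu_\fb$ over fresh $t$. Thus $\int\mathbf F\otimes\mathbf F'\,d\nu_{(\Psi,\fb)}=\langle\mathbf F,\Pi_\Psi\mathbf F'\rangle_{\nu_\fb}$.
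\item For finitary $F,F_2,\dots,F_q$, the number $\Lambda_\fa(F)=\lim\int F^{\otimes q}\,d\nu_\fa$ and the \emph{dual function} $\cD_\fa(F_2,\dots,F_q)=\E_1(1\otimes F_2\otimes\dots\otimes F_q)$. Here $\E_1$ is conditional expectation onto the first coordinate under $\nu_\fa$.
\end{enumerate}
\end{definition}

Note that $\Lambda_\fa(F)=\langle F,\cD_\fa(F,\dots,F)\rangle$, and that for fresh $t$,
\begin{equation}\label{eq:recursion}
\Lambda_{(\Psi,\fb)}(F)=\lim\|\Pi_\Psi F^{\otimes q}\|^2_{\nu_\fb}=\Lambda_\fb\big(F\cdot T_{\Psi(t)}F\big).
\end{equation}

\begin{remark}\label{rmk:factors}
It is immediate that $\cK_{(\Psi,\fb)}$ is a factor containing $\cK_\fb$. (For a product, approximate one function first and then the other.) By induction, $\cK_\fa\subseteq\cK_{\fa'}$ whenever $\fa$ is a subsequence of $\fa'$.

Let $\cL\supseteq\cK_\fb$ be a factor. Applying $\E(\cdot\mid\cL)$ to the approximations in (I) shows that this operator preserves $\cK_{(\Psi,\fb)}$. It also shows that for $F\in\cL$ the $g_l$ may be replaced by elements of $\cL$. By the first fact, the conditional expectations onto the various $\cK_{(\psi,\fb)}$ commute. By the second, $\bigcap_i\cK_{(\psi_i,\fb)}\subseteq\cK_{(\Psi,\fb)}$ for $\Psi=(\psi_1,\dots,\psi_k)$.
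\end{remark}

\begin{lemma}\label{lem:sampling}
Let $F_2,\dots,F_q,F_1',\dots,F_q'$ be finitary and bounded by $1$. Let $W$ be finitary, with values in the closed convex hull in $L^2(\nu_\fb)$ of the translates of $F_1'\otimes\dots\otimes F_q'$. Put $\cD=\E_1((1\otimes F_2\otimes\dots\otimes F_q)W)$.

For each $M$ there are $g_1,\dots,g_M$, bounded by $1$ and involving no further variables, with the following property. Whenever $\lim\|T_\gamma W-W\|_{\nu_\fb}=0$, there are dual functions $c_l$ of $\fb$, bounded by $1$, such that
\[\Big\|T_\gamma\cD-\frac1M\sum_lc_lg_l\Big\|_2\le\frac2{\sqrt M}.\]
\end{lemma}

\begin{proof}
By random sampling, for each value of the variables, $W$ is within $2/\sqrt M$ of an average of $M$ translates $T_{\gamma_l}(F_1'\otimes\dots\otimes F_q')$. In $T_\gamma\cD$, replace $T_\gamma W$ by this average. This gives the assertion with $g_l=T_{\gamma_l}F_1'$ and $c_l=\cD_\fb\big((T_\gamma F_i\cdot T_{\gamma_l}F_i')_{i\ge2}\big)$.
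\end{proof}

\begin{lemma}\label{lem:duality}
Let $F$ and $F'$ be finitary.
\begin{enumerate}
\item The dual functions of $\fa$ lie in $\cK_\fa$.
\item $F\perp\cK_\fa$ if and only if $\Lambda_\fa(F)=0$. In particular, this relation is unaffected by expansions.
\item If $F\perp\cK_{(\Psi,\fb)}$ and $t$ is fresh, then $F\cdot T_{\Psi(t)}F'\perp\cK_\fb$.
\end{enumerate}
\end{lemma}

\begin{proof}
The empty tower is trivial, so let $\fa=(\Psi,\fb)$ and use induction. For (I), apply Lemma \ref{lem:sampling} with $W=\Pi_\Psi(F_1'\otimes\dots\otimes F_q')$ and $\gamma=\Psi(t)$, which is allowed by Theorem \ref{thm:projection}. By (I), $F\perp\cK_\fa$ implies $\Lambda_\fa(F)=0$.

Conversely, suppose that $\Lambda_\fa(F)=0$. For fresh $t$, the value of $\Lambda_\fb$ at both $F\cdot T_{\Psi(t)}F'$ and $F'\cdot T_{\Psi(t)}F$ is $\lim\langle\Pi_\Psi F^{\otimes q},F'^{\otimes q}\rangle=0$. So both functions are orthogonal to $\cK_\fb$, which gives (III). If $H\in\cK_\fa$, then $\langle F,H\rangle=\langle T_{\Psi(t)}F,T_{\Psi(t)}H\rangle$ is approximated arbitrarily well by sums $\sum_l\langle g_lT_{\Psi(t)}F,c_l\rangle$, and these vanish. This gives (II).
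\end{proof}

The next lemma changes the top direction of a tower, at the price of repeating the levels beneath it.

\begin{lemma}\label{lem:concat}
Let $F$ be finitary with $F\not\perp\cK_{(\psi,\fa,\fc)}$, and let $M\in\N$. There is an $L$ with the following property. Let $(\psi_i,\fa_i)$, $i\le L$, be images of $(\psi,\fa)$ under order automorphisms of $\Q$ that fix the variables of $F$ and $\fc$. Put $\fc'=(\fa_L,\dots,\fa_1,\fc)$, and let $\lambda_1,\dots,\lambda_e$ be directions with $F\in\cK_{(\lambda_j,\fc')}$. Then there is $I\subseteq[L]$ of size $M$ such that $F\not\perp\cK_{(\chi,\fc')}$ for every direction $\chi$ that generically lies in the group generated by the $\lambda_j$ and the $\psi_i$, $i\in I$.
\end{lemma}

\begin{proof}
Let $\delta=\|\E(F\mid\cK_{(\psi,\fa,\fc)})\|_2^2>0$, and let $E_i$ be conditional expectation onto $\cK_{(\psi_i,\fc')}$. By symmetry and Remark \ref{rmk:factors}, the $E_i$ are commuting projections with $\langle E_iF,F\rangle\ge\delta$. If every product of $M$ of them annihilated $F$, we would have $L\delta\le(M-1)\|F\|_2^2$. So for large $L$, some $H=\prod_{i\in I}E_iF$ with $|I|=M$ is non-zero, and $\langle F,H\rangle>0$.

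Let $\Psi$ be the level formed by the $\lambda_j$ and the $\psi_i$, $i\in I$. By Remark \ref{rmk:factors}, $H\in\cK_{(\Psi,\fc')}$, so $\Lambda_{(\Psi,\fc')}(F)>0$. By coherence, $\Pi_\Psi\le\Pi_\chi$ generically. Hence $\Lambda_{(\chi,\fc')}(F)>0$ by \eqref{eq:recursion}.
\end{proof}

\section{Basic towers and factors of $X$}\label{sec:basic}

Let $U$ be the group generated by the given maps $v_1,\dots,v_k$. Let $\cM$ be the group of finitary functions generated by the $v(x_\beta)$, $v\in U$. Let $\cM_N$ be the corresponding group of maps on $S^N$, whose coordinates we identify with $N$ increasing variables. Let $\cG$ be the group generated by the maps $t\mapsto v(s+t)-v(s)$, for $v\in U$ and $s\in S$. It has finite rank by Lemma \ref{lem:poly}. Fix an injection $\iota\colon S\to\N$.

\begin{definition}\label{def:basic}
A \emph{basic family} is a map into $\cG$ of one of two kinds:
\begin{enumerate}
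\item $y\mapsto\iota(y)!\,\lambda$ on $S$, where $\lambda\in\cG$;
\item $y\mapsto P(y,\cdot)$ on $S^n$, where $P\in\cM_{n+1}$ and $P(y,0)=0$.
\end{enumerate}
Let $\Theta$ be a finite set of basic families. We write $V=V(\Theta)$ for the subgroup of $\cG$ generated by its elements $\lambda$, and $\cN=\cN(\Theta)$ for the subgroup of $\cM$ generated by all expansions of its polynomials $P$. A basic family is \emph{new} for $\Theta$ if $\lambda$ is not torsion modulo $V$, or if $P\notin\cN$, according to its kind.
\end{definition}

\begin{lemma}\label{lem:chain}
The group $\cN$ is preserved when the variables are replaced by sums over pairwise disjoint, possibly empty, sets of variables, in any order. There is no infinite sequence of basic families in which each is new for the set of its predecessors.
\end{lemma}

\begin{proof}
For $v\in U$ and a finite set $\gamma$ of variables, put $v[\gamma]=\sum_{\beta\subseteq\gamma}(-1)^{|\gamma\setminus\beta|}v(x_\beta)$. This vanishes if $|\gamma|>d$ or if one of its variables is set to $0$, and $v(x_\beta)=\sum_{\emptyset\ne\gamma\subseteq\beta}v[\gamma]$.

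By \eqref{eq:cube}, $\cN$ is preserved when a variable is set to $0$. By inclusion and exclusion, a sum $\sum_\gamma v_\gamma[\gamma]$ therefore lies in $\cN$ if and only if each term does. So $\cN$ is determined by the subgroups $U_j=\{v\mid v[\gamma]\in\cN\text{ for }|\gamma|=j\}$, $j\le d$. Expanding one variable into two shows that $U_j\le U_{j+1}$. A substitution as in the statement turns $v[\gamma]$ into a sum of terms $v[\gamma']$ with $|\gamma'|\ge|\gamma|$, which proves the first assertion.

Adding a new family either raises the torsion-free rank of $V$ or enlarges some $U_j$. Since $\cG$ has finite rank and $U$ is finitely generated, this cannot go on for ever.
\end{proof}

A tower is \emph{basic} if its directions are basic families evaluated at successive disjoint rounds, and the variables of each level follow those of all levels below it. For a level $\Psi=\Psi_y$ of this kind, with variables $y$, the projections $\Pi_{\Psi_y}$ converge strongly in any coherent family indexed by $\cG$. For families of the second kind this is Lemma \ref{lem:strong}. For the first kind it holds because $\Pi_{n!\lambda}$ increases with $n$.

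\begin{lemma}\label{lem:constant}
Let $\cZ$ be a factor of $X$ and $\fa$ a basic tower. The dual functions of $\fa$ with arguments in $\cZ$ belong to $\cZ$, and $\E(f\mid\cK_\fa)=\E(f\mid\cZ\cap\cK_\fa)$ for all $f\in\cZ$.
\end{lemma}

\begin{proof}
Let $\fa'$ be obtained from $\fa$ by moving the variables $y$ of one level to a tuple $y'\gg y$ that still precedes the higher levels. We claim that $\cD_\fa=\cD_{\fa'}$ in $L^2(\Omega)$, for any arguments each of whose variables precedes $y$ or follows $y'$.

Suppose first that the top level is moved, say $\fa=(\Psi_y,\fb)$. It suffices to show that $\lim\|(\Pi_{\Psi_y}-\Pi_{\Psi_{y'}})\mathbf F'\|_{\nu_\fb}=0$, where $\mathbf F'$ is a tensor product of arguments. Fix the variables preceding $y$, which fixes $\nu_\fb$. As a function of the variables following $y'$, $\mathbf F'$ is a single vector in an ultrapower of $L^2(\nu_\fb)$. The projections act on this ultrapower as a coherent family, so strong convergence gives what we need.

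The general case follows by induction on the number of levels above the one moved, because
\[\cD_{(\Psi,\fb)}(F_2,\dots,F_q,F_1',\dots,F_q')=\lim_t\ T_{\Psi(t)}F_1'\cdot\cD_\fb\big((F_i\,T_{\Psi(t)}F_i')_{i\ge2}\big)\]
weakly in $L^2(X)$, with $t$ fresh, and weak limits do not increase norms.

Now take arguments in $\cZ$. By the last formula, all values of the dual function lie in $\cZ$. By the claim, it equals, in $L^2(\Omega)$, its weak limit over the variables of the top level. That limit in turn equals its weak limit over the variables of the next level, and so on. Hence the dual function is an element of $\cZ$.

Finally, $f'=f-\E(f\mid\cZ\cap\cK_\fa)$ is orthogonal to $\cD_\fa(f',\dots,f')\in\cZ\cap\cK_\fa$. So $f'\perp\cK_\fa$ by Lemma \ref{lem:duality}.
\end{proof}

\begin{definition}\label{def:compact}
A factor $\cZ$ of $X$ is \emph{$\Theta$-compact over} a basic tower $\fb$ if $\cZ\subseteq\cK_{(\varphi(y),\fb)}$ for every $\varphi\in\Theta$, where $y$ follows the variables of $\fb$.
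\end{definition}

By symmetry the position of $y$ is immaterial. Hence the property persists when $\fb$ is extended upwards to a longer basic tower.

\begin{lemma}\label{lem:ap}
Let $\cZ$ be $\Theta$-compact over $\fb$. An $L^2$-dense set of $f\in\cZ$ have the following property. There is $C$ such that for every $\eta>0$ there are $g_1,\dots,g_M$, bounded by $C$ and involving only the variables of $\fb$, such that for every $P\in\cN$ in later variables,
\[\Big\|T_Pf-\frac1M\sum_lc_lg_l\Big\|_2<\eta\quad\text{for some } c_l\in\cK_\fb\text{ with }|c_l|\le1.\]
\end{lemma}

\begin{proof}
The functions with this property form a unital algebra, whose closure is the $L^2$ space of a $\sigma$-algebra. So it suffices to show that if $f\in\cZ$, $|f|\le1$, is orthogonal to all of them, then $f=0$. Let $(\Psi_y,\fb)$ be a basic tower whose top level consists of all the families in $\Theta$.

For each value of the variables of $\fb$, $\Pi_{\Psi_y}f^{\otimes q}$ converges in norm to some $W$, and $\Pi_{\varphi(y)}W\to W$ for each $\varphi\in\Theta$. The $P\in\cM$ with $\lim\|T_PW-W\|=0$ form a group that is closed under expansion. By Theorem \ref{thm:projection} it contains the polynomials of $\Theta$, and so it contains $\cN$.

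By Lemmas \ref{lem:sampling} and \ref{lem:constant}, the function $\cD_{(\Psi_y,\fb)}(f,\dots,f)$ lies in $\cZ$ and has the stated property. It is therefore orthogonal to $f$, so $f\perp\cK_{(\Psi_y,\fb)}$. But $f\in\cK_{(\Psi_y,\fb)}$ by Remark \ref{rmk:factors}.
\end{proof}

\section{Absence of compactness implies multiple mixing}\label{sec:mixing}

In this section, $\cZ$ is $\Theta$-compact over the basic tower $\fb$, and all other variables follow those of $\fb$. A family is \emph{torsion} if all its values are torsion modulo $V$.

\subsection{Control by a tower with one parameter}

\begin{lemma}\label{lem:pet}
Let $P_0,\dots,P_m\in\cM_N$, $m\ge1$, be pairwise incongruent modulo $\cN$. There are $K_0$ and new families $\varphi_1,\dots,\varphi_r$ of the second kind on a common $S^n$, depending only on the $P_i$ and $\Theta$, with the torsion families listed last, such that the following holds. If $x$ is a $K$-round variable in $S^N$ with $K\ge K_0$, if $f_i\in\cZ$, and if $\prod_iT_{P_i(x)}f_i\not\perp\cK_\fb$, then
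\[f_0\not\perp\cK_{(\varphi_1(h),\dots,\varphi_r(h),\fb)},\]
where each $\varphi_j(h)$ is a level and $h$ is an $(r+2)$-round variable.
\end{lemma}

\begin{proof}
We work with lists of polynomials $P\in\cM$ in $x$ and some parameters. Each entry carries one of the functions $f_i$, denoted $f_P$. Call the list \emph{active} if $\prod T_Pf_P\not\perp\cK_\fb$. Subtracting one polynomial from every entry preserves this property.

Write $P\approx Q$ if $P-Q$ is congruent modulo $\cN$ to a polynomial not involving $x$. Let $\deg P$ be the least $e$ for which $\partial_{h_1}\cdots\partial_{h_e}P\approx0$, where the differences act on $x$ and the $h_i$ are new parameters. By Lemma \ref{lem:chain}, $\approx$ is preserved by $x\mapsto x+h$ and by setting parameters to $0$. We have $\deg(P\pm Q)\le\max(\deg P,\deg Q)$, and $\deg\partial_hP=\deg P-1$ when $\deg P\ge1$.

\emph{The elimination step.} Choose some of the variables that make up $x$, and let $\sigma$ replace each of them, $z$, by $z'+z$, where $z'$ is a new variable placed just before $z$. We claim that an active list stays active if we delete the entries $P\approx0$ and replace each other entry $P$ by the two entries $P$ and $\sigma P$.

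Let $F$ be the product of the $T_Pf_P$ with $P\not\approx0$. By Lemma \ref{lem:ap}, the product of the deleted factors can be approximated by sums $\sum c_lg_l$ with $c_l\in\cK_\fb$ and $g_l$ not involving $x$. Hence $\Lambda_\fb(gF)\ne0$ for some finitary $g$ not involving $x$. Split each chosen $z$ into consecutive variables $z_1,\dots,z_L$, and let $\sigma_l$ replace $z$ by $z_l+\dots+z_L$. Then $\lim\langle g^{\otimes q},(\sigma_lF)^{\otimes q}\rangle_{\nu_\fb}=\Lambda_\fb(gF)$ for every $l$. For large $L$, Bessel's inequality gives $l<l'$ with $\Lambda_\fb(\sigma_lF\cdot\sigma_{l'}F)\ne0$. This product is an expansion of $\sigma F\cdot F$, and the claim follows.

\emph{Reduction to degree one.} Subtract the $P_i$ for which $\deg(P_0-P_i)$ is largest. We now have an active list with a distinguished entry, again called $P_0$, which carries $f_0$, has maximal degree $e\ge1$, and is not $\approx$ to any other entry. Say that $P$ and $Q$ have the same leading term if $\deg(P-Q)<\deg P$. The \emph{weight} of the list is $(w_d,\dots,w_1)$, where $w_j$ counts the leading terms of degree $j$.

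If $e\ge2$, perform the elimination step on all variables in the first $r+2$ rounds of $x$, where $r$ is specified below. Then $\sigma$ is $x\mapsto x+h'$ for a new parameter $h'\in S^N$. Next, subtract an old entry $Q(x)$ of least positive degree. If possible, we choose $Q$ with a leading term different from that of $P_0$; otherwise we take $Q=P_0$. The weight decreases lexicographically.

The new distinguished entry is $P_0(x+h')-Q(x)$. Its degree is $e$ in the first case and $e-1$ in the second, and this is maximal in both. It is not $\approx P_0(x)-Q(x)$, because $e\ge2$. Setting $h'=0$ shows that it is not $\approx$ to any other entry either.

After finitely many steps, $e=1$. Let $h\in S^n$ collect the parameters introduced (or be a dummy parameter, if there are none). With its coordinates suitably ordered, $h$ is an $(r+2)$-round variable.

\emph{The linear case.} Let $Q_1,\dots,Q_r$ represent the $\approx$-classes in the list other than that of $P_0$. The manipulations above were formal, so $r$ does not depend on the numbers of rounds. Put $K_0=2r+2$.

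A polynomial $P$ of degree $1$ satisfies $P(x)-P(0)\equiv\sum_i(P(x_ie_i)-P(0))$ modulo $\cN$, where $te_i\in S^N$ has $t$ in coordinate $i$ and $0$ elsewhere. So for each $j$ there is a coordinate $i(j)$ for which
\[\varphi_j(h)(t)=(P_0-Q_j)(te_{i(j)},h)-(P_0-Q_j)(0,h)\]
is not in $\cN$. These are new families. Number the classes so that the torsion families come last.

For $j=1,\dots,r$ in turn, subtract an entry of the $j$-th class, and perform the elimination step on the single variable in coordinate $i(j)$ of round $r+2+j$. Call the new variable $t_j$. This removes the $j$-th class and creates no new classes. Each entry in the class of $P_0$ acquires a companion that differs from it by $\varphi_j(h)(t_j)$ modulo $\cN$.

At the end only the class of $P_0$ remains. Subtract the distinguished entry, and use Lemma \ref{lem:ap} to remove the shifts by elements of $\cN$. We obtain functions $g_\omega$, involving only the variables of $\fb$, such that
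\[f_0\prod_{0\ne\omega\in\{0,1\}^r}T_{\sum_j\omega_j\varphi_j(h)(t_j)}\,g_\omega\ \not\perp\ \cK_\fb .\]
Since $h\ll t_1\ll\dots\ll t_r$, the conclusion follows from $r$ applications of Lemma \ref{lem:duality} (III).
\end{proof}

\subsection{Separating the parameters}

Call a basic tower \emph{admissible} if each of its levels is a single family that is new for $\Theta$.

\begin{lemma}\label{lem:separation}
Let $\varphi_1,\dots,\varphi_r$ and $h$ be as in Lemma \ref{lem:pet}. If $f\in\cZ$ and $f\not\perp\cK_{(\varphi_1(h),\dots,\varphi_r(h),\fb)}$, then $f\not\perp\cK_{(\fa,\fb)}$ for some admissible $\fa$ whose variables follow those of $\fb$.
\end{lemma}

\begin{proof}
Fix a variable $x_0$ between those of $\fb$ and those of $h$. In this proof, intervals are bounded open intervals of variables following $x_0$, $F$ is a finite product of translates $T_\gamma f$, and $\fc$ is a tower containing $\fb$ as a subsequence. By $\Theta$-compactness and Remark \ref{rmk:factors},
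\begin{equation}\label{eq:lattice}
F\in\cK_{(\iota(x_0)!\lambda,\,\fc)}\quad\text{for each of the generators }\lambda\text{ of }V.
\end{equation}
We prove two claims about a list $\varphi_1,\dots,\varphi_r$ of new families of the second kind. Each has the following conclusion.
\begin{quote}
$(*)$ If $F$ and $\fc$ have no variables in the given intervals and $F\not\perp\cK_{(\varphi_1(h),\dots,\varphi_r(h),\fc)}$, then $F\not\perp\cK_{(\fa,\fc)}$ for some admissible $\fa$ with variables in $J$.
\end{quote}
Such a statement remains true when further levels, with no variables in the given intervals, are placed on top of both towers. Indeed, by \eqref{eq:recursion} they can be absorbed into $F$.

\emph{Claim 1. Suppose that all the families are torsion. Let $J\ll J'$ be intervals and $h=z+w+y'$, where $z$ has at least $r+1$ rounds in $J$, $y'$ is a round in $J'$, and $w$ is $0$ or a sum of rounds between $J$ and $J'$. Then $(*)$ holds.}

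We use induction on $r$, the case $r=0$ being trivial. Write $z=z'+y$, where $y$ is the last round of $z$. Take $L$ from Lemma \ref{lem:concat}, for $M=\rho(\rho+2)$. Choose intervals $J_1\ll\dots\ll J_L\ll y$ inside $J$ and $J_1'\ll\dots\ll J_L'$ inside $J'$. Let $z_i$ and $y_i$ be copies of $z'$ and $y'$ in $J_i$ and $J_i'$, and put
\[h_i=z_i+y+w+y_i,\qquad\fa_i=(\varphi_2(h_i),\dots,\varphi_r(h_i)).\]
Modulo $\iota(x_0)!\,V$, the values of $\varphi_1$ generate a torsion group. So by Lemma \ref{lem:generation}, for any $I\subseteq[L]$ of size $M$, generically
\[\varphi_1(y)\in\iota(x_0)!\,V+\langle\varphi_1(h_i)\mid i\in I\rangle.\]
By Lemma \ref{lem:concat} and \eqref{eq:lattice}, $F\not\perp\cK_{(\varphi_1(y),\fa_L,\dots,\fa_1,\fc)}$.

Only $\fa_i$ has variables in $J_i\cup J_i'$. By the induction hypothesis, with $y+w$ in place of $w$, we may replace each $\fa_i$ in turn by an admissible tower $\fa_i'$ with variables in $J_i$. The tower $(\varphi_1(y),\fa_L',\dots,\fa_1')$ is admissible, which proves the claim.

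\emph{Claim 2. Suppose that the torsion families come last and that $h$ has at least $r+2$ rounds, all in an interval $J$. Then $(*)$ holds.}

If all the families are torsion, cut $J$ in two just before the last round of $h$ and apply Claim 1. Otherwise, $\varphi_1$ has a value $\lambda$ that is not torsion modulo $V$. Take $L$ from Lemma \ref{lem:concat}, for $M=\rho$. Inside $J$, choose intervals $J_1\ll\dots\ll J_L$, a copy $h_i$ of $h$ in each $J_i$, and a variable $y\gg J_L$.

For $|I|=\rho$, Lemma \ref{lem:poly} (III) shows that $\lambda$ is generically torsion modulo $\langle\varphi_1(h_i)\mid i\in I\rangle$. Since $y$ comes later, $\iota(y)!\,\lambda$ generically lies in this group. With $\fa_i$ defined as before, Lemma \ref{lem:concat} gives $F\not\perp\cK_{(\iota(y)!\lambda,\fa_L,\dots,\fa_1,\fc)}$. The top family is new, and by induction on $r$ we may replace each $\fa_i$ by an admissible tower in $J_i$. This proves the claim.

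The lemma is the case $F=f$, $\fc=\fb$ of Claim 2.
\end{proof}

\subsection{Multiple mixing}

There are countably many families that are new for $\Theta$. List them as $\chi_1,\chi_2,\dots$, with each occurring infinitely often. Put $\fb_0=\fb$ and $\fb_j=(\chi_j(y_j),\fb_{j-1})$, where $y_1\ll y_2\ll\cdots$ lie in a bounded interval. (If there are no new families, put $\fb_j=\fb$.) Let $\cK$ be the factor of $\Omega$ generated by the $\cK_{\fb_j}$, and let $\cY$ be the factor of $X$ generated by the factors $\cZ_j=\cZ\cap\cK_{\fb_j}$.

\begin{theorem}\label{thm:mixing}
Let $P_0,\dots,P_m\in\cM_N$ be pairwise incongruent modulo $\cN$, and let $f_0,\dots,f_m\in\cZ$. If $K$ is large and $x$ is an expansion of a $K$-round variable that follows all the $y_j$, then
\[\E\Big(\prod_iT_{P_i(x)}f_i\ \Big|\ \cK\Big)=\prod_iT_{P_i(x)}\E(f_i\mid\cY).\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:constant} and martingale convergence, $\E(f\mid\cK)=\E(f\mid\cY)$ for $f\in\cZ$. This settles the case $m=0$. For $m\ge1$, by multilinearity it suffices to show that the product is orthogonal to $\cK$ when one of the functions, say $f_0$, is.

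Suppose instead that the product is not orthogonal to some $\cK_{\fb_j}$. By Lemma \ref{lem:duality} (II), we may take $x$ to be a $K$-round variable. Lemmas \ref{lem:pet} and \ref{lem:separation}, applied over $\fb_j$, give an admissible $\fa$ with $f_0\not\perp\cK_{(\fa,\fb_j)}$; note that $K_0$ does not depend on $j$. An order automorphism of $\Q$ carries $(\fa,\fb_j)$ to a subsequence of some $\fb_{j'}$. Hence $f_0\not\perp\cK$, a contradiction.
\end{proof}

\section{Multiple recurrence}\label{sec:recurrence}

Call a factor $\cZ$ of $X$ \emph{recurrent} if, for every $\cZ$-measurable set $A$ of positive measure, every $N$, and every finite $\mathcal A\subseteq\cM_N$,
\[\tau\Big(\prod_{P\in\mathcal A}T_{P(x)}1_A\Big)>0\]
whenever $x$ is a $K$-round variable and $K$ is sufficiently large.

The factor generated by an increasing sequence of recurrent factors $\cZ_j$ is recurrent. Indeed, for large $j$ the set $B=\{\E(1_A\mid\cZ_j)>1-1/(2|\mathcal A|)\}$ has positive measure, and the integral for $A$ is at least half of the integral for $B$.

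We will use the polynomial Hales--Jewett theorem.

\begin{theorem}[Bergelson--Leibman \cite{BL99}]\label{thm:phj}
For all $e,d,m\in\N$ there is $N'$ such that, for every $m$-coloring of the subsets of $[N']^d\times[e]$, there are a subset $D$ and a non-empty $\beta\subseteq[N']$ with $D\cap(\beta^d\times[e])=\emptyset$ for which $D$ and the sets $D\cup(\beta^d\times\{i\})$, $i\le e$, all have the same color.
\end{theorem}

\begin{lemma}\label{lem:lift}
Let $\cZ$ be $\Theta$-compact over a basic tower $\fb$. If $\cZ\cap\cK_\fb$ is recurrent, then so is $\cZ$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:chain}, we may assume that the lemma holds for $\Theta\cup\{\chi\}$ whenever $\chi$ is new for $\Theta$. In the notation of Theorem \ref{thm:mixing}, $\cZ_j$ is $(\Theta\cup\{\chi_j\})$-compact over $\fb_{j-1}$, and $\cZ_j\cap\cK_{\fb_{j-1}}=\cZ_{j-1}$. So every $\cZ_j$ is recurrent, and hence so is $\cY$.

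Let $f=1_A\in\cZ$ with $\mu(A)>0$, and let $\mathcal A\subseteq\cM_N$ be finite. Choose $w_1,\dots,w_b\in\cM_N$, pairwise incongruent modulo $\cN$, and $0=u_1,\dots,u_a\in\cN\cap\cM_N$, so that every element of $\mathcal A$ has the form $u_i+w_j$. Fix $0<\delta<\mu(A)$ and $0<\eps<\delta^b/(10ab)$. Choose $\tilde f\in\cZ$ with the property in Lemma \ref{lem:ap}, with constant $C$, so close to $f$ that
\[B=\big\{\E(f\mid\cY)>\delta,\ \E((f-\tilde f)^2\mid\cY)<\eps^2\big\}\]
has positive measure.

\emph{The number of colors.} Let $g_1,\dots,g_M$ be vectors of norm at most $C$ in a Hilbert space. The averages $\frac1M\sum c_lg_l$ with $|c_l|\le1$ lie in the image of a unit ball under an operator of Hilbert--Schmidt norm at most $C$. So they are within $\eps$ of a ball of radius $C$ in a subspace of dimension at most $C^2/\eps^2$. Hence there is $m=m(C,\eps)$, independent of $M$, that bounds the size of any $3\eps$-separated set of such averages.

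\emph{The grid.} Take $N'$ from Theorem \ref{thm:phj} with $e=ab$, and order the coordinates $(x_{n,n'})$ of $S^{NN'}$ lexicographically. For $P\in\cM_N$ and $\beta\subseteq[N']$, define $P^\beta\in\cM_{NN'}$ by evaluating $P$ at $(\sum_{n'\in\beta}x_{n,n'})_{n\le N}$. Then $P^\beta$ is a sum of terms indexed by the non-empty $\gamma\subseteq\beta$ with $|\gamma|\le d$, the term for $\gamma$ being an alternating sum of the $P^{\gamma'}$, $\gamma'\subseteq\gamma$. Assign that term to one element of $[N']^d$ whose set of entries is $\gamma$, and assign $0$ to the remaining elements.

Doing this for each pair $(u_i,w_j)$ and summing over subsets of $[N']^d\times[ab]$, we obtain a finite set $\mathcal Q$ of pairs $(u,w)$ of elements of $\cM_{NN'}$, with $u\in\cN$. By Theorem \ref{thm:phj}, every $m$-coloring of $\mathcal Q$ contains a monochromatic set
\begin{equation}\label{eq:mono}
\{(u+u_i^\beta,\ w+w_j^\beta)\mid i\le a,\ j\le b\},\qquad\beta\ne\emptyset.
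\end{equation}
Evaluate all these polynomials at a $K$-round variable in $S^{NN'}$ that follows all the $y_j$. Take $K$ so large that Theorem \ref{thm:mixing} applies to $w_1,\dots,w_b$ and that the $\cK$-measurable set $B'\subseteq\Omega$ with indicator $\prod_{(u,w)\in\mathcal Q}T_{u+w}1_B$ has positive measure. The latter is possible because $\cY$ is recurrent.

\emph{The coloring.} Write $\|F\|_\omega=\E(F^2\mid\cK)(\omega)^{1/2}$. For fixed $w$, the functions $T_{u+w}\tilde f$ are approximated in $L^2$ by averages $\frac1M\sum c_lT_wg_l$, where $c_l\in\cK$, $|c_l|\le1$, and the $g_l$ do not depend on $u$. Along a subsequence, the approximations converge in $\|\cdot\|_\omega$ for almost every $\omega$. So for almost every $\omega$, a $4\eps$-separated set of these functions has at most $m$ elements.

Hence, for almost every $\omega\in B'$, there is an $m$-coloring of $\mathcal Q$ such that $\|T_{u+w}\tilde f-T_{u'+w}\tilde f\|_\omega\le8\eps$ whenever $(u,w)$ and $(u',w)$ have the same color. By the definition of $B$, the corresponding translates of $f$ are then within $10\eps$. Take a monochromatic set \eqref{eq:mono}. At $\omega$ we have
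\begin{align*}
\E\Big(\prod_{i,j}T_{u+w+u_i^\beta+w_j^\beta}f\ \Big|\ \cK\Big)
&\ge\E\Big(\prod_jT_{u+w+w_j^\beta}f\ \Big|\ \cK\Big)-10ab\eps\\
&=\prod_jT_{u+w+w_j^\beta}\E(f\mid\cY)-10ab\eps\ \ge\ \delta^b-10ab\eps\ >\ 0.
\end{align*}
The equality is Theorem \ref{thm:mixing}, which applies because $w_j^\beta$ is $w_j$ evaluated at an expansion of a $K$-round variable.

There are only finitely many choices of $(u,w,\beta)$, so for one of them the product on the left has positive integral. Applying $T_{-u-w}$ and undoing the expansion, we get $\tau(\prod_{i,j}T_{(u_i+w_j)(x)}f)>0$ for a $K$-round variable $x$ in $S^N$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $S$ be an abelian group of finite rank, let $G$ be an abelian group, and let $v_1,\dots,v_k\colon S\to G$ be polynomial maps vanishing at $0$. Let $(T_g)_{g\in G}$ be a measure preserving action on a probability space $(X,\mu)$, and suppose $\mu(A)>0$. For every idempotent ultrafilter $p$ on $S$,
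\[\lim_{s\to p}\ \mu\big(A\cap T_{v_1(s)}^{-1}A\cap\dots\cap T_{v_k(s)}^{-1}A\big)>0.\]
In particular, the set $R$ in \eqref{eq:returns} is IP$^*$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:lift} with $\cZ=L^\infty(X)$ and with $\Theta$ and $\fb$ empty. The trivial factor is recurrent, so $L^\infty(X)$ is recurrent. Take $N=1$ and $\mathcal A=\{0,v_1,\dots,v_k\}$. A $K$-round variable in $S$ is an expansion of a single variable, so the limit is positive. Thus $R$ belongs to every idempotent ultrafilter.
\end{proof}

\begin{corollary}\label{cor:fields}
Let $\KK$ be a number field, let $v_1,\dots,v_k\colon\KK^a\to\KK^b$ be polynomials vanishing at $0$, and let $E\subseteq\KK^b$ satisfy $d^*(E)>0$. Every IP set in $\KK^a$ contains an element $s$ for which
\[d^*\big(\{x \mid x,\,x+v_1(s),\dots,x+v_k(s)\in E\}\big)>0.\]
\end{corollary}

\begin{proof}
The group $\KK^a$ has rank $a[\KK:\Q]$. Put $G=\KK^b$, and choose an invariant mean on $G$ that is positive on $E$. Its image under $x\mapsto(1_E(x+g))_{g\in G}$ defines a shift invariant probability measure $\mu$ on $\{0,1\}^G$. If $A$ is the set of points whose coordinate at $0$ is $1$, then $\mu(\bigcap_iT_{g_i}^{-1}A)$ is the mean of $\bigcap_i(E-g_i)$ for any finitely many $g_i\in G$. Now apply Theorem \ref{thm:main}.
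\end{proof}

\end{document}
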